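\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\I}{\operatorname{Id}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Continuous solutions of the Parker problem\\ for force-free magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

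\begin{abstract}
We show that every smooth, null-free magnetic field in a slab, with uniform flux through the two plates, is topologically equivalent to a force-free field that is continuous up to the plates and H\"older continuous between them. The equivalence fixes all footpoints. Hence, contrary to the strong form of Parker's conjecture, no braiding of the field lines forces an equilibrium to have tangential discontinuities. The proof combines a Nash iteration with a linear decoupling step, modelled on the Newton step for two-dimensional fluids, in which the direction of the field plays the role of time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the equations of a force-free magnetic field,
\begin{equation}\label{ff}
\begin{cases}
\curl B\times B=0,\\
\div B=0,
\end{cases}
\end{equation}
mainly in the slab $\T^2\times(0,L)$, where $\T=\R/\Z$. We write $z$ for the third coordinate and call the two boundary components the \emph{plates}. The system describes the equilibria of a perfectly conducting plasma with negligible gas pressure, such as the solar corona. Since $\curl B\times B=\div(B\otimes B-\frac12|B|^2\I)$ for smooth solenoidal fields, a continuous field $B$ on an open set $\Omega$ is called \emph{force-free} if
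\begin{itemize}
\item[(a)] $\int_\Omega (B\otimes B-\frac12|B|^2\I):\nabla\varphi\,dx=0$ for every $\varphi\in C_c^\infty(\Omega;\R^3)$;
\item[(b)] $\int_\Omega B\cdot\nabla\phi\,dx=0$ for every $\phi\in C_c^\infty(\Omega)$.
\end{itemize}

An ideal incompressible motion changes a field $B_0$ into $\Psi_*B_0=(D\Psi\,B_0)\circ\Psi^{-1}$, where $\Psi$ is a volume-preserving diffeomorphism. If $\Psi$ is only a volume-preserving homeomorphism, $B_0$ is smooth and $B$ is continuous, we write $B=\Psi_*B_0$ when $\Psi\circ\gamma$ is an integral curve of $B$ for every integral curve $\gamma$ of $B_0$. In the slab the field lines are \emph{tied}: $\Psi$ has to fix every point of the plates.

In 1972 Parker \cite{Parker72} asked whether a uniform field that has been braided can relax to an equilibrium with the same topology. He argued that this is almost never possible without singularities, and he based his theory of coronal heating on this claim \cite{Parker94}. Two forms of his conjecture should be distinguished:
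\begin{itemize}
\item[(i)] for most topologies there is no smooth equilibrium;
\item[(ii)] for most topologies there is not even a continuous equilibrium, so that tangential discontinuities (current sheets) are unavoidable.
\end{itemize}
Arguments have been given on both sides, for example in \cite{vB} and \cite{NB}; the review \cite{PH} describes the debate. Smooth force-free fields with small currents were constructed by Bineau \cite{Bineau}, but their topology is not prescribed. For closed field lines and closed domains, the corresponding relaxation problem goes back to Arnold \cite{Arnold} and Moffatt \cite{Moffatt}. In toroidal domains, Enciso and Peralta-Salas \cite{EP} proved a statement of type (i) for a locally generic set of fields.

More is known about weak equilibria when a gas pressure is allowed, that is, for $\curl B\times B=\nabla p$, which is the steady Euler system. Choffrut and Sz\'ekelyhidi \cite{CS} established an $h$-principle for its bounded solutions. The work closest to ours is that of Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. On $\T^3$ and in toroidal domains they constructed H\"older continuous steady Euler flows that are conjugate to a given smooth field. Their equilibria are supported by a pressure, whereas \eqref{ff} imposes four equations on three unknowns. To our knowledge, the existence of continuous force-free fields with an arbitrary prescribed topology was open, with or without plates.

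We prove that such fields exist, so that form (ii) of the conjecture is false.

\begin{thm}[\textbf{Main Theorem}]\label{main}
There are absolute constants $\alpha,\delta_0,C>0$ with the following property. Let $\Omega=\T^2\times(0,L)$, and let $B_0\in C^\infty(\overline\Omega;\R^3)$ be divergence-free and nowhere zero, with $B_0\cdot e_3=1$ on the plates. Then there are a nowhere vanishing force-free field
\[
B\in C^0(\overline\Omega)\cap C^\alpha_{\mathrm{loc}}(\Omega),\qquad B\cdot e_3=1\ \text{ on the plates},
\]
and a volume-preserving homeomorphism $\Psi$ of $\overline\Omega$ such that $B=\Psi_*B_0$. The map $\Psi$ fixes the plates pointwise and is homotopic to the identity relative to them.

If moreover $B_0=e_3$ near the plates and $\sup|B_0-e_3|\le\delta\le\delta_0$, then one can achieve $\sup|B-e_3|\le C\delta^{1/12}$.
\end{thm}

For example, take any smooth area-preserving motion of the footpoints. After a change of time it is generated by a field $v(\cdot,s)$ on $\T^2$, $0\le s\le1$, that vanishes near $s=0$ and $s=1$. The theorem applies to $B_0=(L^{-1}v(\cdot,z/L),1)$. Thus every braid is realized by a continuous equilibrium, which in Parker's regime of large $L$ is uniformly close to $e_3$.

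\begin{rem}
Theorem \ref{main} does not decide form (i). We do not claim that $B$ minimizes the magnetic energy, or that a particular relaxation dynamics selects it. The exponent $\alpha$ is small, and $\curl B$ is only known to be a distribution. Integral curves of a H\"older field need not be unique; the field lines of $B$ are the family singled out by $\Psi$.
\end{rem}

Theorem \ref{main} rests on a result for general domains. From now on $\Omega$ is an open subset of $\R^3$, $\T^2\times\R$ or $\T^3$, and $\cS$ is the space of symmetric $3\times3$ matrices. A \emph{strict subsolution} is a smooth pair $(B,M):\Omega\to\R^3\times\cS$ such that
\begin{equation}\label{sub}
\div B=0,\qquad \div\big(M-\tfrac12(\tr M)\I\big)=0,\qquad B\neq0,\qquad R:=M-B\otimes B>0.
\end{equation}
With $e=B/|B|$, its \emph{width} $\omega=\omega(B,M)>0$ is defined pointwise by
\begin{equation}\label{width}
\omega^2=\frac{\tr R}{\tr M}+\frac{e\cdot Re}{\mu},\qquad \mu:=\min\{n\cdot Rn:\ |n|=1,\ n\perp e\}.
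\end{equation}

\begin{thm}\label{interior}
There are absolute constants $\alpha,C>0$ with the following property. Let $(B_0,M_0)$ be a strict subsolution on $\Omega$ for which there is a continuous unit vector field orthogonal to $B_0$, and let $d:\Omega\to(0,\infty)$ be continuous. Then there are a force-free field $B$ and a volume-preserving homeomorphism $\Psi$ of $\Omega$, with $B,\Psi,\Psi^{-1}\in C^\alpha_{\mathrm{loc}}(\Omega)$, such that
\[
B=\Psi_*B_0,\qquad |B|^2=\tr M_0,\qquad |B-B_0|\le C\,\omega(B_0,M_0)\sqrt{\tr M_0},\qquad |\Psi^{\pm1}-\id|\le d .
\]
Moreover, $(B,\Psi)$ is a locally uniform limit of pairs $((\Psi_q)_*B_0,\Psi_q)$, where the $\Psi_q$ are smooth volume-preserving diffeomorphisms.
\end{thm}

The choice $M_0=\frac13r^2\I$ gives equilibria in which magnetic pressure and magnetic tension are balanced separately.

\begin{cor}
Let $B_0$ be a smooth, divergence-free, nowhere vanishing field on $\T^3$ that admits a continuous orthogonal unit vector field. For every constant $r>\sqrt3\sup|B_0|$ there is a field $B=\Psi_*B_0\in C^\alpha(\T^3)$ with $|B|\equiv r$, $\div B=0$ and $\div(B\otimes B)=0$.
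\end{cor}

The proof is an iteration in the tradition of Nash \cite{Nash} and of De Lellis and Sz\'ekelyhidi \cite{DLS}. Its building blocks are fields of constant length that depend only on $\xi\cdot x$ and are orthogonal to $\xi$. Blocks with different normals $\xi$ cannot be kept apart across the field. This is the obstacle met in two-dimensional fluids, and indeed, for nearly uniform fields, \eqref{ff} reduces formally to the planar Euler equations with $z$ as time \cite{vB}. Giri and Radu \cite{GR} removed the obstacle by a linear \emph{Newton step}, which makes the stress oscillate in time so that only one direction is needed at each instant (see also \cite{CL}). Koley \cite{Koley} extended this decoupling to the Euler--Boussinesq system, where a second balance law has to be corrected along with the momentum. We use the same idea, with the following changes.

First, the second balance law is now the component of the force along $B$. It acts like a local energy equality (compare \cite{Isett}) and prevents us from switching waves on and off along a field line. Our Newton step therefore turns the direction of the stress while keeping its trace. It oscillates in the direction $R^{-1}B$, and for this direction the linear correction can be placed entirely in the stress. Afterwards $M$ is supported, at every point and up to a small error, on a single plane containing $B$.

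Second, the Nash step realizes this planar stress by one family of waves. The plane field is not integrable, and we handle this by a version of Gromov's one-dimensional convex integration \cite{Gromov} with several phases. The idea of preserving the topology by adding every wave through a volume-preserving diffeomorphism is taken from \cite{EPP}.

Third, continuity up to the plates requires a subsolution whose width tends to zero there. It plays the role of the adapted subsolutions used for the Cauchy problem in \cite{DS}.

For the time-dependent equations of ideal magnetohydrodynamics, we mention the recent Onsager-type theorem of Giardi and Sz\'ekelyhidi \cite{GS}.

The paper is arranged as follows. Section \ref{s:pre} contains notation and two geometric lemmas. In Section \ref{s:ind} we state the iterative proposition and derive both theorems. Section \ref{s:setup} constructs the waves used in the Newton step of Section \ref{s:newton} and in the Nash step of Section \ref{s:nash}. The subsolution near the plates is built in Appendix \ref{s:app}.

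\section{Preliminaries and Mathematical Framework}\label{s:pre}

Unless stated otherwise, $C$ and the constants implicit in $O(\cdot)$ are absolute. The open ball with centre $x$ and radius $s$ is $D(x,s)$, and $cD$ is the ball concentric with $D$ with $c$ times its radius. We write $\|f\|_0=\sup|f|$ and $\|f\|_1=\|f\|_0+\|\nabla f\|_0$, also for Lipschitz $f$.

\subsection{Gauges and coverings}
A small absolute constant $\ell_*\le\frac1{100}$ will be fixed in Sections \ref{s:newton} and \ref{s:nash}. A \emph{gauge} is a function $\ell:\Omega\to(0,\ell_*]$ with
\[
|\ell(x)-\ell(y)|\le\tfrac1{10}|x-y|,\qquad \ell(x)\le\tfrac1{10}\dist(x,\partial\Omega).
\]
Every positive continuous function $f$ dominates a gauge, namely
\[
\ell(x)=\inf_{y\in\Omega}\Big(\min\{f(y),\ell_*,\tfrac1{10}\dist(y,\partial\Omega)\}+\tfrac1{10}|x-y|\Big).
\]
If $\ell$ is a gauge, then so is $\ell^Q$ for every $Q\ge1$.

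A locally Lipschitz function $f$ of $x\in\Omega$, and possibly of further variables, is \emph{moderate} if $|f|+|\nabla f|\le\ell(x)^{-N}$ for some exponent $N$, where $\nabla$ refers to all variables. We do not compute these exponents, but we keep to the following rule: \emph{the exponents in a conclusion depend only on the exponents in the hypotheses}. In particular, they do not depend on $\Omega$, $\ell$ or $\ell_*$. Constants can be absorbed into exponents because $\ell\le\frac1{100}$. Sums and products of moderate functions are moderate. So are inverses and square roots of moderate functions, or symmetric matrix fields, that are bounded below by a power of $\ell$.

\begin{lem}\label{cover}
There is an absolute integer $J$ with the following property. For every gauge $\ell$ there is a locally finite family of balls $D_i=D(x_i,\ell(x_i))$ such that the balls $\frac12D_i$ cover $\Omega$, and the family splits into $J$ classes of pairwise disjoint balls.
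\end{lem}

\begin{proof}
Take a maximal family for which the balls $\frac15D_i$ are disjoint. For each $x$ there is then an $i$ with $|x-x_i|<\frac15(\ell(x)+\ell(x_i))$, which gives $x\in\frac12D_i$. If two of the $D_i$ meet, the ratio of their radii is at most $11/9$. Comparing volumes, we see that each $D_i$ meets a bounded number of others. The classes can therefore be assigned greedily.
\end{proof}

\subsection{Geometric lemmas}
A \emph{state} is a pair $u=(b,m)\in\R^3\times\cS$ with $\tr m=1$. We put $R(u)=m-b\otimes b$, so that $\tr R(u)=1-|b|^2$. The state is \emph{strict} if $b\ne0$ and $R(u)>0$. In that case $e$, $\mu$ and $\omega$ are defined as in \eqref{width}. For a unit vector $\xi$, let
\[
\cV_\xi=\{(W,Z)\in\R^3\times\cS:\ W\cdot\xi=0,\ Z\xi=0,\ \tr Z=0\}.
\]
The orthogonal projection $\Pi_\xi$ onto $\cV_\xi$ depends smoothly on $\xi$. The first lemma is the basis of the Newton step, and the second is the basis of the Nash step.

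\begin{lem}\label{geo1}
Let $u=(b,m)$ be a strict state, let $R=R(u)$, and define
\[
\nu=\frac{R^{-1}e}{|R^{-1}e|},\qquad \sigma=\frac1{e\cdot R^{-1}e},\qquad S=R-\sigma\,e\otimes e,\qquad \rho=\tr S .
\]
Then $S\nu=0$, and $S\ge\mu\I$ on $\nu^\perp$. For every unit vector $n\perp\nu$, the pair
\[
u_n=(b,\ b\otimes b+\sigma\,e\otimes e+\rho\,n\otimes n)
\]
is a state with $u_n-u\in\cV_\nu$. Furthermore $|e\times n|\ge e\cdot\nu>0$, $|n\cdot e|\le\omega$ and $\sigma\le\omega^2\rho$.
\end{lem}

\begin{proof}
The Cauchy--Schwarz inequality $(y\cdot e)^2\le(y\cdot Ry)(e\cdot R^{-1}e)$ shows that $S\ge0$, and $SR^{-1}e=0$ by the choice of $\sigma$. The quadratic forms $S$ and $R$ agree on the plane $e^\perp$. By the min--max principle, the two largest eigenvalues of $S$ are thus at least $\mu$. In particular $\rho\ge2\mu$.

Next, $u_n-u=(0,\rho\,n\otimes n-S)$ belongs to $\cV_\nu$. The number $|e\times n|$ is the distance from $e$ to the line $\R n\subset\nu^\perp$, so it is at least $e\cdot\nu$. Finally, $S\ge\mu\,n\otimes n$ gives
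\[
\mu(n\cdot e)^2+\sigma\le e\cdot Se+\sigma=e\cdot Re\le\omega^2\mu .\qedhere
\]
\end{proof}

\begin{lem}\label{geo2}
In the setting of Lemma \ref{geo1}, there are unit vectors $c_0,\dots,c_3$ in the span of $e$ and $n$, none of them parallel to $e$, and weights $p_k>0$ with sum $1$, such that
\[
u_n=\sum_{k=0}^3p_k\,(c_k,c_k\otimes c_k),\qquad |c_k-b|\le9\omega .
\]
\end{lem}

\begin{proof}
Let $y$ be one of the two vectors $\sqrt\rho\,n\pm\sqrt\sigma\,e$, and let $\hat y=y/|y|$. The line $b+\R\hat y$ meets the unit sphere at the points $b+t_\pm\hat y$, where
\[
t_\pm=-b\cdot\hat y\pm\sqrt{(b\cdot\hat y)^2+\rho+\sigma};
\]
here we used $\rho+\sigma=1-|b|^2$. These points are not parallel to $e$. The probability measure giving them the masses $|t_\mp|/(t_+-t_-)$ has mean $b$ and covariance $(\rho+\sigma)\hat y\otimes\hat y$. Average the two measures so obtained with the weights $|y|^2/(2\rho+2\sigma)$, whose sum is $1$. The result has mean $b$ and covariance $\rho\,n\otimes n+\sigma\,e\otimes e$, as required.

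The estimate is trivial if $\omega>\frac12$. Otherwise Lemma \ref{geo1} gives $|y|\ge\frac12\sqrt\rho$ and $|e\cdot\hat y|\le4\omega$. Hence $|t_\pm|\le2|b\cdot\hat y|+\sqrt{\tr R}\le9\omega$.
\end{proof}

\subsection{Potentials and inverse divergence}
To localize waves in the stress we use the linearized Cotton--York tensor \cite{York}. For a smooth field $h$ of symmetric matrices, set
\[
(\mathcal Gh)_{ij}=\epsilon_{ikl}\epsilon_{jmn}\partial_k\partial_mh_{ln},\qquad
(\mathcal Ch)_{ij}=\epsilon_{ikl}\partial_k\big((\mathcal Gh)_{lj}-\tfrac12\delta_{lj}\tr\mathcal Gh\big).
\]

\begin{lem}\label{cotton}
The field $\mathcal Ch$ is symmetric, trace-free and divergence-free. Let $X_\xi$ be the matrix of $y\mapsto\xi\times y$. If $(0,Z)\in\cV_\xi$, then $X_\xi Z$ is symmetric and $\mathcal C(f(\xi\cdot x)X_\xi Z)=f'''(\xi\cdot x)Z$ for every smooth function $f$.
\end{lem}

\begin{proof}
The field $\mathcal Gh$ is symmetric and divergence-free. Hence $H=\mathcal Gh-\frac12(\tr\mathcal Gh)\I$ is symmetric and satisfies $\div H=\nabla\tr H$. It follows that $\tr\mathcal Ch=0$ and $\epsilon_{mij}(\mathcal Ch)_{ij}=\partial_jH_{mj}-\partial_m\tr H=0$. Also $\partial_i(\mathcal Ch)_{ij}=0$. On $\xi^\perp$ the matrix $X_\xi$ is a rotation by a right angle, so it anticommutes with the trace-free symmetric matrices of that plane. Thus $X_\xi Z$ is again such a matrix, and for $h=fX_\xi Z$ we get $\mathcal Gh=-f''X_\xi Z$ and $\mathcal Ch=-f'''X_\xi^2Z=f'''Z$.
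\end{proof}

For a vector field $F$ of mean zero on $\T^2$, the symmetric tensor $(\cR F)_{ij}=\Delta^{-1}(\partial_iF_j+\partial_jF_i-\delta_{ij}\div F)$ satisfies $\div\cR F=F$. Both $\cR$ and $\nabla\Delta^{-1}$ are convolutions with integrable kernels. They therefore map bounded sequences in $L^\infty(\T^2)$ that tend weakly to zero to sequences that tend uniformly to zero.

\section{Induction Scheme}\label{s:ind}

We modify a subsolution $(B,M)$ only by replacing it with $(\Phi_*B,M+G)$. Here $\Phi$ is a smooth volume-preserving diffeomorphism of $\Omega$, and $G$ is smooth, symmetric, trace-free and divergence-free. We call such a pair $(\Phi,G)$ a \emph{perturbation}. It preserves the differential equations in \eqref{sub} and the function $r=\sqrt{\tr M}$. The state of $(B,M)$ is $u=(b,m)=(B/r,M/r^2)$, and $\omega(u)=\omega(B,M)$.

\subsection{Main proposition}
Along with the subsolution we carry a locally Lipschitz unit vector field $a$. For a gauge $\ell$, the inductive assumptions are
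\begin{gather}
\ell\le r\le\ell^{-1},\qquad |\nabla r|+|\nabla B|+|\nabla M|+|\nabla a|\le\ell^{-1},\label{ind1}\\
|b|\ge\ell,\qquad R(u)\ge\ell\I,\qquad |a\cdot e|\le\tfrac12 .\label{ind2}
\end{gather}

\begin{prop}\label{mainprop}
There is an absolute constant $K\ge5$ with the following property. Let $(B,M)$ be a strict subsolution that satisfies \eqref{ind1}--\eqref{ind2} for some $a$ and some gauge $\ell$. Then there are a perturbation $(\Phi,G)$ and a unit vector field $a'$ such that $(B',M')=(\Phi_*B,M+G)$ and $a'$ satisfy \eqref{ind1}--\eqref{ind2} with $\ell^K$ in place of $\ell$. The new state $u'=(b',m')$ and the map $\Phi$ satisfy
\begin{equation}\label{concl}
|b'-b|\le20\,\omega(u),\qquad \omega(u')\le2\ell,\qquad |\Phi^{\pm1}-\id|\le\ell^{10},\qquad |D\Phi^{\pm1}|\le\ell^{-K}.
\end{equation}
\end{prop}

\subsection{Proof of Theorem \ref{interior}, assuming Proposition \ref{mainprop}}
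Choose a smooth unit field $a_0$ with $|a_0\cdot B_0|\le\frac12|B_0|$, and then a gauge $\ell_0\le d$ for which \eqref{ind1}--\eqref{ind2} hold. Apply Proposition \ref{mainprop} repeatedly with the gauges $\ell_q=\ell_0^{K^q}$. We obtain subsolutions $(B_q,M_q)$ with $B_q=(\Psi_q)_*B_0$, where $\Psi_0=\id$ and $\Psi_{q+1}=\Phi_q\circ\Psi_q$. By \eqref{concl},
\begin{equation}\label{incr}
|B_1-B_0|\le20\,r\,\omega(u_0),\qquad |B_{q+1}-B_q|\le40\,r\,\ell_{q-1}\quad(q\ge1).
\end{equation}

Fix $x_0\in\Omega$, and put $D=D(x_0,\ell_0(x_0))$ and $s=2\ell_0(x_0)$. Then $s^2\le\ell_0\le s$ on $D$. The maps $\Phi_q^{\pm1}$ move points of $D$ by at most $s^{10K^q}$, and the sum of these numbers is less than $\frac14\ell_0(x_0)$. So all the intermediate points in the compositions $\Psi_q^{\pm1}(x)$, $x\in\frac12D$, lie in $D$. On $\frac12D$ the chain rule gives
\[
|D\Psi_q^{\pm1}|\le\prod_{j=1}^qs^{-2K^j}\le s^{-4K^q}.
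\]
Since $\Psi_{q+1}^{-1}=\Psi_q^{-1}\circ\Phi_q^{-1}$, we have $|\Psi_{q+1}^{\pm1}-\Psi_q^{\pm1}|\le s^{6K^q}$ on $\frac14D$.

Thus on $\frac14D$, up to constants depending on $x_0$, the $q$-th increments of the three sequences $B_q$, $\Psi_q$, $\Psi_q^{-1}$ are bounded by $s^{K^{q-1}}$, and their gradients by $s^{-4K^{q+1}}$. By interpolation, the sequences converge in $C^\alpha_{\mathrm{loc}}(\Omega)$ for $\alpha=1/(5K^2)$. The last two limits are inverse to each other. Hence $\Psi=\lim\Psi_q$ is a homeomorphism. It preserves volume and satisfies $|\Psi^{\pm1}-\id|\le\ell_0\le d$.

Let $B=\lim B_q$. For an integral curve $\gamma$ of $B_0$ we may pass to the limit in
\[
\Psi_q(\gamma(t))=\Psi_q(\gamma(0))+\int_0^tB_q(\Psi_q(\gamma(t')))\,dt',
\]
so $B=\Psi_*B_0$. The matrices $M_q-B_q\otimes B_q$ are positive, with trace at most $4r^2\ell_{q-1}^2$. Therefore $M_q\to B\otimes B$ locally uniformly, so $B$ is force-free and $|B|=r$. Finally, $\omega(u_0)^2\ge3\ell_0$, and summing \eqref{incr} gives $|B-B_0|\le Cr\omega(u_0)$. \qed

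\subsection{Proof of the Main Theorem \ref{main}}
For integers $k\ge2$, set $\rho_k=k^{-2}$, $\sigma_k=k^{-5/2}$ and
\[
\mathsf M_k(B)=B\otimes B+\rho_k\big(|B|^2\I-B\otimes B\big)+2\sigma_k\I .
\]
Fix a constant $C_1$ and let $k$ be large in terms of $C_1$. Since $k^{-3}\ll\sigma_k\ll\rho_k$, the definition \eqref{width} shows that
\begin{equation}\label{ref}
\tfrac12\le|B|\le2,\quad|M-\mathsf M_k(B)|\le C_1k^{-3}\quad\Longrightarrow\quad M>B\otimes B,\quad\tr M\le C,\quad\omega\le Ck^{-1/4}.
\end{equation}
The following result is proved in Appendix \ref{s:app}.

\begin{prop}\label{layer}
Let $k_0$ be an integer larger than a suitable absolute constant, and let $h>0$. On $\T^2\times(0,\infty)$ there are a strict subsolution $(\tilde B,\tilde M)$ and a smooth volume-preserving diffeomorphism $\Xi$, with $\tilde B=\Xi_*e_3$, such that:
\begin{itemize}
\item[(a)] for $z\ge h$ we have $\Xi=\id$, $\tilde B=e_3$ and $\tilde M=\mathsf M_{k_0}(e_3)$;
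\item[(b)] $\Xi$ preserves $z$, $|\Xi-\id|\le z$, $\tilde B\cdot e_3=1$, and $\tilde B$ extends continuously to $z=0$;
\item[(c)] $\tr\tilde M\le C$, $|\tilde B-e_3|+\omega(\tilde B,\tilde M)\le Ck_0^{-1/4}$, and $\omega(\tilde B,\tilde M)\to0$ uniformly as $z\to0$.
\end{itemize}
\end{prop}

\noindent\textbf{Straightening near the plates.} Let $B^s=(1-s)B_0+se_3$ for $0\le s\le1$. For $x\in\T^2$ and small $z\ge0$, let $\Gamma_s(x,z)$ be the point reached at time $z$ on the integral curve of $B^s$ from $(x,0)$. Since $\div B^s=0$ and $B^s\cdot e_3=1$ on the plate, $\Gamma_s$ is a volume-preserving embedding of a collar. It fixes the plate and sends $e_3$ to $B^s$. The field $Y=(\partial_s\Gamma_s)\circ\Gamma_s^{-1}$ is divergence-free and vanishes at $z=0$, so $Y=\curl A$ with $A=\int_0^z(Y_2,-Y_1,0)\,dz'$. Let $\chi(z)$ be a cut-off supported in a thin collar and equal to $1$ near $0$. The flow of $\curl(\chi A)$ from $s=0$ to $s=1$ preserves volume, fixes the plates, and equals $\Gamma_1\circ\Gamma_0^{-1}$ near $z=0$.

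We argue in the same way at $z=L$. We may therefore assume that $B_0=e_3$ within distance $2h$ of the plates, for some $h<\min\{L,1\}/10$.

\smallskip\noindent\textbf{The subsolution.} Fix an admissible $k_0$. For $z\le h$, take $(\tilde B,\tilde M,\Xi)$ from Proposition \ref{layer}. For $z\ge L-h$, take its image under the reflection $z\mapsto L-z$, with the sign of $\tilde B$ reversed. In between, put $\Xi=\id$, $\tilde B=B_0$ and
\[
\tilde M=\mathsf M_{k_0}(e_3)+P(z)(\I+e_3\otimes e_3).
\]
Here $P\in C_c^\infty((h,L-h))$ is non-negative, and $P\ge\|B_0\|_0^2$ on $[2h,L-2h]$. The last term contributes the divergence-free tensor $-P(z)(\I-e_3\otimes e_3)$ to $\tilde M-\frac12(\tr\tilde M)\I$. As $\mathsf M_{k_0}(e_3)>e_3\otimes e_3$, the pair $(\tilde B,\tilde M)$ is a strict subsolution on $\Omega$. Moreover $\tilde B=\Xi_*B_0$.

\smallskip\noindent\textbf{Conclusion.} The plane bundle $\tilde B^\perp$ is trivial over $\{z=h\}$, which is a deformation retract of $\Omega$. Hence it is trivial over $\Omega$. Theorem \ref{interior}, with $d=\frac1{10}\min\{1,z,L-z\}$, gives a nowhere vanishing force-free field $B=\Psi'_*\tilde B$. By (c), $B-\tilde B\to0$ at the plates. So $B$ is continuous on $\overline\Omega$, and $B\cdot e_3=1$ on the plates.

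The map $\Psi=\Psi'\circ\Xi$ extends by the identity to a homeomorphism of $\overline\Omega$. It moves points by less than $\frac14$, so it is homotopic to the identity relative to the plates. The relation $B=\Psi_*B_0$ extends to the endpoints of the field lines by continuity.

Suppose finally that $B_0=e_3$ near the plates and $\|B_0-e_3\|_0\le\delta\le\delta_0$, with $\delta>0$. No straightening is needed. We take $k_0=\lfloor\delta^{-1/3}\rfloor$ and $P=0$. Then $|\mathsf M_{k_0}(e_3)-\mathsf M_{k_0}(B_0)|\le Ck_0^{-3}$. By \eqref{ref} and (c), $(\tilde B,\tilde M)$ is a strict subsolution of width at most $Ck_0^{-1/4}$, provided $\delta_0$ is small. Hence $\|B-e_3\|_0\le Ck_0^{-1/4}\le C\delta^{1/12}$. \qed

\section{Set up for the Newton and Nash Steps}\label{s:setup}

We first add a single plane wave inside a ball.

\begin{lem}\label{wave}
There is an absolute constant $K_0$ with the following property. Let $A\ge2$, let $D$ be a ball with radius in $[A^{-1},1]$, and let $\xi$ be a unit vector. Let $B$ be a smooth vector field on $D$. Let $U=(W,Z):D\times\T\to\cV_\xi$ be Lipschitz, have mean zero in $\theta\in\T$, and vanish for $x\notin\frac34D$. Assume that $\|B\|_1,\|U\|_1\le A$, and that either $W=0$ or $\xi\cdot B\ge A^{-1}$ on $D$.

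Then there are a number $\lambda>0$ and a perturbation $(\Phi,G)$, with $\Phi-\id$ and $G$ compactly supported in $D$, such that
\[
\big|(\Phi_*B-B,G)(x)-U(x,\lambda\xi\cdot x)\big|\le A^{-1},\qquad
\lambda+\|D\Phi^{\pm1}\|_0+\|\Phi_*B\|_1+\|G\|_1\le A^{K_0}.
\]
If $W=0$, then $\Phi=\id$.
\end{lem}

\begin{proof}
The function $W/(\xi\cdot B)$, taken to be zero if $W=0$, has Lipschitz norm at most $CA^4$. Let $V$ and $\bar Z$ be the mollifications of $W/(\xi\cdot B)$ and $Z$ in $(x,\theta)$ at scale $cA^{-6}$, with $c$ a small absolute constant. They are compactly supported in $D\times\T$, have mean zero in $\theta$, and satisfy
\begin{equation}\label{moll}
(V,\bar Z)\in\cV_\xi,\qquad |(\xi\cdot B)V-W|+|\bar Z-Z|\le\tfrac12A^{-1}.
\end{equation}
Let $A_1\ge A$ be a fixed power of $A$ that bounds their derivatives up to order four. The frequency $\lambda$ will be a much larger fixed power of $A$. A superscript $[k]$ denotes the $k$-th primitive in $\theta$ with mean zero, and all profiles are evaluated at $(x,\lambda\xi\cdot x)$. Set
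\[
G=\lambda^{-3}\,\mathcal C\big(X_\xi\bar Z^{[3]}\big),\qquad v=-\lambda^{-2}\curl\big(\xi\times V^{[2]}\big).
\]
By Lemma \ref{cotton}, $G$ is symmetric, trace-free and divergence-free, with $G=\bar Z+O(A_1/\lambda)$ and $\|G\|_1\le CA_1\lambda$. Similarly,
\[
v=\lambda^{-1}V^{[1]}+O(A_1\lambda^{-2}),\qquad Dv=V\otimes\xi+O(A_1/\lambda),\qquad |D^2v|\le CA_1\lambda .
\]

Let $\Phi_t$ be the flow of $v$, and let $\Phi=\Phi_1$. Fix $x$ and put $y=\Phi(x)$. Since $\xi\cdot V^{[1]}=0$, both the position $\Phi_t(x)$ and the phase $\lambda\xi\cdot\Phi_t(x)$ vary by $O(A_1/\lambda)$ for $0\le t\le1$. Hence
\[
Dv(\Phi_t(x))=H+E_t,\qquad H=V(y,\lambda\xi\cdot y)\otimes\xi,\qquad E_t=O(A_1^2/\lambda).
\]
The matrix $H$ satisfies $H^2=0$. Therefore $Y_t=(\I-tH)D\Phi_t(x)$ solves $\partial_tY_t=(\I-tH)E_t(\I+tH)Y_t$, and $Y_t=\I+O(A_1^4/\lambda)$. It follows that
\[
D\Phi_t(x)=\I+tH+O(A_1^5/\lambda),\qquad |D\Phi_t(x)^{\pm1}|\le CA_1 .
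\]
Duhamel's formula for the twice differentiated flow equation now gives $|D^2\Phi|\le CA_1^5\lambda$. Finally,
\[
\Phi_*B(y)=D\Phi(x)B(x)=B(y)+(\xi\cdot B(y))\,V(y,\lambda\xi\cdot y)+O(A_1^6/\lambda).
\]
Together with \eqref{moll} and the chain rule, these bounds prove the lemma.
\end{proof}

Next we allow the normal $\xi$ to vary. The increment has to be close to a prescribed path at \emph{every} point, including the points where cut-off functions vary.

\begin{prop}\label{lam}
Let $\ell$ be a gauge. Let the following be moderate: a smooth vector field $B$, a unit vector field $\xi$, a map $U=(W,Z)$ on $\Omega\times[0,3]$, and weights $p_0,\dots,p_3\ge0$ with sum $1$. Assume that
\[
U(x,t)\in\cV_{\xi(x)},\qquad \sum_{k=0}^3p_k(x)U(x,k)=0,
\]
and that either $W=0$ or $\xi\cdot B\ge\ell^N$ for some $N$. Then there are a moderate function $\Theta:\Omega\to[0,3]$ and a perturbation $(\Phi,G)$ such that
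\[
\big|(\Phi_*B-B,G)(x)-U(x,\Theta(x))\big|\le\ell(x)^{10},\qquad |\Phi^{\pm1}-\id|\le\ell^{10}.
\]
The fields $\Phi_*B$ and $G$ are moderate, and $|D\Phi^{\pm1}|$ is bounded by a power of $\ell^{-1}$. If $W=0$, then $\Phi=\id$.
\end{prop}

\begin{proof}
Let $N$ be a common exponent for all the hypotheses, and let $\vartheta=\ell^Q$ with $Q$ large in terms of $N$. Apply Lemma \ref{cover} to the gauge $\vartheta$. For $1\le j\le J$, choose a moderate function $\chi_j:\Omega\to[0,1]$ that equals $1$ on the balls $\frac12D_i$ of class $j$ and vanishes outside the balls $\frac34D_i$ of that class. Then $\max_j\chi_j=1$ everywhere.

\smallskip\noindent\textbf{A parameter with prescribed distribution.} The function $\kappa(\theta)=2\dist(\theta,\Z)$ maps the Lebesgue measure of $\T$ to that of $[0,1]$. For $\theta=(\theta_1,\dots,\theta_J)\in\T^J$, let
\[
V(x,\theta)=\sum_{j=1}^J\chi_j(x)\kappa(\theta_j),\qquad F(x,s)=\big|\{\theta\in\T^J:\ V(x,\theta)\le s\}\big| .
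\]
Integrating first in a variable $\theta_j$ with $\chi_j(x)=1$, we see that $F(x,\cdot)$ is $1$-Lipschitz. Consequently $|F(x,s)-F(x',s)|\le\sum_j|\chi_j(x)-\chi_j(x')|$. The function $Y(x,\theta)=F(x,V(x,\theta))$ is therefore moderate. Since $F(x,\cdot)$ is the continuous distribution function of $V(x,\cdot)$, the function $Y(x,\cdot)$ is uniformly distributed on $[0,1]$ for each $x$.

Write $\langle s\rangle=\min\{\max\{s,0\},1\}$ and define
\[
t(x,\theta)=\sum_{k=1}^3\Big\langle\frac{Y(x,\theta)-p_0(x)-\dots-p_{k-1}(x)}{\vartheta(x)}\Big\rangle\in[0,3].
\]
This function is moderate, and it does not depend on $\theta_j$ where $\chi_j(x)=0$. Outside a set of $\theta$ of measure at most $3\vartheta$, it agrees with a function that takes the value $k$ on a set of measure $p_k$, for $k=0,\dots,3$. Put
\[
U_j(x,\theta_1,\dots,\theta_j)=\int_{\T^{J-j}}U(x,t(x,\theta))\,d\theta_{j+1}\cdots d\theta_J\in\cV_{\xi(x)} .
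\]
Then $U_J=U(x,t(x,\theta))$ and $|U_0|\le C\vartheta\ell^{-N}$. The difference $U_j-U_{j-1}$ has mean zero in $\theta_j$ and vanishes where $\chi_j=0$.

\smallskip\noindent\textbf{Adding the classes one at a time.} Start from $B^0=B$ and $G^0=0$. We construct moderate fields $B^j,G^j$ and phases $\theta_j(x)$ such that
\begin{equation}\label{mart}
\big|(B^j-B,G^j)(x)-U_j(x,\theta_1(x),\dots,\theta_j(x))\big|\le C_N\,\vartheta\,\ell^{-2N}.
\end{equation}
The phase $\theta_j$ is defined only on the balls of class $j$, where its gradient is bounded by a power of $\ell^{-1}$. This suffices, because $\theta_j$ plays no role where $\chi_j=0$. For $j=0$, \eqref{mart} has just been shown.

Assume \eqref{mart} for $j-1$. Let $D_i$ be a ball of class $j$, put $\xi_i=\xi(x_i)$, and consider on $D_i\times\T$ the profile
\[
(x,\theta)\mapsto\Pi_{\xi_i}(U_j-U_{j-1})(x,\theta_1(x),\dots,\theta_{j-1}(x),\theta).
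\]
It is moderate, has mean zero in $\theta$, and vanishes outside $\frac34D_i$. On $D_i$ we have $|\xi-\xi_i|\le C_N\vartheta\ell^{-N}$, so the projection changes the profile by at most $C_N\vartheta\ell^{-2N}$. If $W=0$, the profile has no vector part. Otherwise we use that the vector part of $U_{j-1}$ is orthogonal to $\xi(x)$, so that \eqref{mart} gives
\[
\xi_i\cdot B^{j-1}\ge\xi\cdot B-C_N\vartheta\ell^{-2N}\ge\tfrac12\ell^N\quad\text{on }D_i .
\]
Thus Lemma \ref{wave} applies to $B^{j-1}$ on $D_i$, with $A$ a sufficiently large power of $\ell(x_i)^{-1}$. It yields a frequency $\lambda_i$ and a perturbation supported in $D_i$. The balls of class $j$ are disjoint and locally finite, so these perturbations combine to a single one, $(\Phi_j,G_j)$. Set $B^j=(\Phi_j)_*B^{j-1}$, $G^j=G^{j-1}+G_j$, and $\theta_j(x)=\lambda_i\xi_i\cdot x$ on $D_i$. Then \eqref{mart} holds for $j$.

Finally, let $\Phi=\Phi_J\circ\dots\circ\Phi_1$, $G=G^J$ and $\Theta(x)=t(x,\theta_1(x),\dots,\theta_J(x))$. Each $\Phi_j$ maps the balls of class $j$ to themselves, so $|\Phi^{\pm1}-\id|\le C\vartheta$. The number $J$ of steps is absolute. All the claims now follow if $Q$ is large enough.
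\end{proof}

\section{Newton Step}\label{s:newton}

In this section and the next, the data are as in Proposition \ref{mainprop}. By \eqref{ind1}--\eqref{ind2}, the functions $r$, $r^{-1}$, $B$, $M$, $u$, $e$ and $a$ are moderate with absolute exponents. So all the exponents that appear below are absolute as well.

\subsection{Reserving a small stress}
The new subsolution has to be strict. To ensure this, put $\tau=(1-2\ell^2-\ell^4)^{1/2}$ and define affine maps of states by
\[
\mathcal A_x(b,m)=\big(\tau b,\ \ell^2\I+(1-3\ell^2)m\big).
\]
For a unit vector $c$ we have
\begin{equation}\label{reserve}
R\big(\mathcal A_x(c,c\otimes c)\big)=\ell^2(\I-c\otimes c)+\ell^4\,c\otimes c .
\end{equation}
We work with the state $\bar u=(\bar b,\bar m)=\mathcal A_x^{-1}u$. An increment $(W,Z)$ of $\bar u$ corresponds to the increment
\[
\mathcal L_x(W,Z)=\big(r\tau W,\ r^2(1-3\ell^2)Z\big)
\]
of $(B,M)$. The map $\mathcal L_x$ preserves every space $\cV_\xi$.

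The vector $\bar b$ is a positive multiple of $b$, and $|\bar u-u|\le C\ell^2$. If $\ell_*$ is small, \eqref{ind2} thus gives $\frac12R(u)\le R(\bar u)\le2R(u)$. Hence $\bar u$ is strict, and
\begin{equation}\label{ubar}
\tfrac12\ell\I\le R(\bar u)\le\I,\qquad \omega(\bar u)\le2\omega(u).
\end{equation}
Let $\mu,\nu,\sigma,S,\rho$ and $\bar u_n$ be the objects attached to $\bar u$ in Lemma \ref{geo1}. By \eqref{ubar}, the fields $\nu,\sigma,S,\rho$ are moderate, and
\begin{equation}\label{lower}
\min\{\mu,\ \sigma,\ \rho,\ e\cdot\nu\}\ge\tfrac12\ell .
\end{equation}
Consequently $\sqrt S=\sqrt{S+\nu\otimes\nu}-\nu\otimes\nu$ is moderate too.

\subsection{Newton perturbation}
The vector $a-\frac{a\cdot\nu}{e\cdot\nu}\,e$ is orthogonal to $\nu$, and its length is at least $\sqrt3/2$ by \eqref{ind2}. Let $a_1$ be its normalization, and let $a_2=\nu\times a_1$. For $t\in[0,3]$ set
\[
s(x,t)=\sqrt S\,\Big(\cos\frac{\pi t}2\,a_1+\sin\frac{\pi t}2\,a_2\Big),\qquad n(x,t)=\frac{s(x,t)}{|s(x,t)|}.
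\]
Since $|s|^2\ge\mu$, the unit vector $n(x,t)$ is moderate. It is orthogonal to $\nu$. Moreover,
\[
S=s(x,0)\otimes s(x,0)+s(x,1)\otimes s(x,1).
\]
Put $p_k=|s(x,k)|^2/\rho$ for $k=0,1$, and $p_2=p_3=0$. These weights have sum $1$, and the path
\[
U(x,t)=\mathcal L_x\big(\bar u_{n(x,t)}-\bar u\big)=\mathcal L_x\big(0,\ \rho\,n(x,t)\otimes n(x,t)-S\big)\in\cV_{\nu(x)}
\]
satisfies $\sum_kp_kU(x,k)=0$. Its vector part is zero. Proposition \ref{lam}, applied with the normal $\nu$, gives a perturbation $(\id,G^{(1)})$ and a moderate function $\Theta^{(1)}$.

\subsection{Output of the Newton step}
From now on $n$ denotes the moderate unit field $n(x,\Theta^{(1)}(x))$. The field $B$ has not changed. Since $r\ge\ell$, the state of $(B,M+G^{(1)})$ equals
\begin{equation}\label{newtonout}
\mathcal A_x(\bar u_n)+O(\ell^8).
\end{equation}
Both components of $\bar u_n$ are supported on the plane spanned by $e$ and $n$. So only one wave direction remains at each point.

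\section{Nash Step}\label{s:nash}

\subsection{Nash perturbation}
By Lemma \ref{geo1} and \eqref{lower}, $|e\times n|\ge\frac12\ell$. Therefore
\[
\xi=\frac{e\times n}{|e\times n|},\qquad f=\xi\times e
\]
are moderate unit fields, and $(e,f)$ is an orthonormal basis of the span of $e$ and $n$.

Let $c_k$ and $p_k$ be given by Lemma \ref{geo2} for $\bar u_n$. In the formulas of its proof we have $|y|\ge\sqrt\rho\,|e\times n|$ and $t_+-t_-\ge2\sqrt\rho$. By \eqref{lower}, all the denominators and all the arguments of square roots are then bounded below by powers of $\ell$. So $c_k$ and $p_k$ are moderate. Since $c_k\ne-e$, we can write
\[
c_k=\cos\phi_k\,e+\sin\phi_k\,f
\]
with continuous angles $\phi_k\in(-\pi,\pi)$. These angles are moderate, because their sines and cosines are.

Let $\phi(x,t)$ be the piecewise affine function of $t\in[0,3]$ with $\phi(x,k)=\phi_k(x)$, and put $c(x,t)=\cos\phi\,e+\sin\phi\,f$. The distance $|c-\bar b|$ increases with $|\phi|\in[0,\pi]$. Lemma \ref{geo2} and \eqref{ubar} therefore give
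\begin{equation}\label{arc}
|c(x,t)-\bar b(x)|\le18\,\omega(u(x))\qquad\text{for all }t\in[0,3].
\end{equation}

The path $(c,c\otimes c)-\bar u_n$ lies in $\cV_\xi$, and the average of its values at $t=0,\dots,3$ with the weights $p_k$ is zero. However $\xi\cdot B=0$, whereas Proposition \ref{lam} requires the field to cross the wave fronts. So we tilt the normal slightly and define
\[
\xi'=\cos(\ell^{10})\,\xi+\sin(\ell^{10})\,e,\qquad
U(x,t)=\mathcal L_x\,\Pi_{\xi'(x)}\big((c,c\otimes c)(x,t)-\bar u_n(x)\big).
\]
The projection changes the path by $O(\ell^{10})$ and keeps its average equal to zero. Also $\xi'\cdot B=\sin(\ell^{10})|B|\ge\ell^{13}$. Proposition \ref{lam}, applied with the normal $\xi'$, now gives a perturbation $(\Phi,G^{(2)})$ and a moderate function $\Theta^{(2)}$. We set
\[
B'=\Phi_*B,\qquad G=G^{(1)}+G^{(2)},\qquad M'=M+G,\qquad a'=\xi .
\]

\subsection{Verification of the inductive estimates}
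Write $c=c(x,\Theta^{(2)}(x))$. By \eqref{newtonout} and Proposition \ref{lam}, the new state is
\[
u'=\mathcal A_x(c,c\otimes c)+O(\ell^8).
\]
In view of \eqref{reserve}, this means that
\[
b'=\tau c+O(\ell^8),\qquad R(u')=\ell^2(\I-c\otimes c)+\ell^4\,c\otimes c+O(\ell^8).
\]
Recall that $\xi\cdot c=0$. If $\ell_*$ is small enough, we conclude that
\[
|b'|\ge\tfrac12,\qquad R(u')\ge\ell^5\I,\qquad |a'\cdot b'|\le\tfrac12|b'|,\qquad \omega(u')^2=3\ell^2+O(\ell^4)\le4\ell^2 .
\]
This gives \eqref{ind2} for the gauge $\ell^K$, for any $K\ge5$, as well as the second bound in \eqref{concl}. From \eqref{arc} and $\omega(u)^2\ge3\ell$ we get
\[
|b'-b|\le18\,\omega(u)+C\ell^2\le20\,\omega(u).
\]
The bound on $\Phi^{\pm1}-\id$ is part of Proposition \ref{lam}. The function $r$ is unchanged. The fields $B'$, $M'$ and $a'$ are moderate, and $|D\Phi^{\pm1}|$ is bounded by a power of $\ell^{-1}$, all with absolute exponents. So \eqref{ind1} for the gauge $\ell^K$ and the last bound in \eqref{concl} hold for a large absolute $K$. This proves Proposition \ref{mainprop}. \qed

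\appendix

\section{Subsolutions Adapted to the Plates}\label{s:app}

Here we prove Proposition \ref{layer}. Points are written $(x,z)$ with $x\in\T^2$ and $z\ge0$. Horizontal vectors and matrices are regarded as three-dimensional ones by adding zero entries. We use the variable $T=M-\frac12(\tr M)\I$, so that $M=T-(\tr T)\I$. The matrix $\mathsf M_k(B)$ corresponds to
\[
\mathsf T_k(B)=(1-\rho_k)B\otimes B-\big(\tfrac12|B|^2+\sigma_k\big)\I .
\]
A \emph{pair of level $k$} consists of smooth divergence-free fields $B=(v,1)$ and $T$ on $\T^2\times[0,\infty)$, with $T$ symmetric and $T=\mathsf T_k(B)$ at $z=0$. We denote by $\varphi_z$ the area-preserving flow of $v$, with $z$ as time and $\varphi_0=\id$.

\begin{lem}\label{bstep}
Let $(B,T)$ be a pair of level $k\ge2$ with $|v|\le1$, and let $\varepsilon=k^{-3/2}$. For every sufficiently small $h>0$ there is a pair $(B',T')$ of level $k+1$, with flow $\varphi'_z$, such that
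\begin{itemize}
\item[(a)] $(B',T',\varphi'_z)=(B,T,\varphi_z)$ for $z\ge h$;
\item[(b)] $|B'-B|\le C\varepsilon$ and $|T'-\mathsf T_{k+1}(B')|\le C\varepsilon^2$ for $z\le h$.
\end{itemize}
\end{lem}

\begin{proof}
Let $v_0=v(\cdot,0)$. Take $h$ so small that, for $z\le h$,
\begin{equation}\label{hsmall}
|T-\mathsf T_k(B)|\le\varepsilon^2,\qquad |D\varphi_z-\I|\le\varepsilon,\qquad |v(\varphi_z(x),z)-v_0(x)|\le\varepsilon .
\end{equation}
Put $\beta=(1-\rho_k)/(1-\rho_{k+1})$ and
\[
E=2(\rho_k-\rho_{k+1})+2(\sigma_k-\sigma_{k+1})+(1-\beta^2)|v_0|^2 .
\]
Then $0<1-\beta\le C\varepsilon^2$ and $0<E\le C\varepsilon^2$.

\smallskip\noindent\textbf{A wave on the plate.} Fix a field $W=\nabla^\perp\psi$, with $\psi$ smooth and compactly supported in the disc $\{|y|<\frac12\}$, such that
\[
\int|W|^2\,dy=1,\qquad |W|\le C,\qquad |W\cdot e_1|\le\varepsilon .
\]
For instance, $\psi$ may be a multiple of $\chi(y)\sin(Ny_1)$, with a fixed cut-off $\chi$ and $N$ large. For an integer $\lambda$, divide $\T^2$ into squares of side $1/\lambda$. On the square with centre $x_*$, choose a rotation $O$ such that $v_0(x_*)\in\R\,Oe_1$, and set
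\[
w(x)=\sqrt{E(x_*)}\;O\,W\big(\lambda O^{-1}(x-x_*)\big).
\]
The field $w$ has a smooth stream function that tends uniformly to zero as $\lambda\to\infty$. Also $|w|^2\to E$ weakly. For large $\lambda$ we have
\begin{equation}\label{wb}
|w|\le C\varepsilon,\qquad |v_0\cdot w|\le C\varepsilon^2 .
\end{equation}
After multiplying $w$ by a constant that tends to $1$, we may assume that the function
\[
f=\tfrac12(E-|w|^2)-\beta\,v_0\cdot w
\]
has mean zero. It satisfies $|f|\le C\varepsilon^2$ and tends weakly to zero.

\smallskip\noindent\textbf{The new field.} Let $g\in C_c^\infty([0,h))$ satisfy $|g|\le1$, $g=1$ near $0$, and $\int_0^hg=0$. Put $Y=(\beta-1)v_0+w$, and let $\exp(tY)$ be its flow. Define
\[
\varphi'_z=\varphi_z\circ\exp\Big(\Big(\int_0^zg\Big)Y\Big),\qquad v'=v+g\,(\varphi_z)_*Y,\qquad B'=(v',1).
\]
Differentiation in $z$ shows that $\varphi'_z$ is the flow of the divergence-free field $v'$. Clearly $\varphi'_z=\varphi_z$ for $z\ge h$.

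Let $\tilde w=(\varphi_z)_*w$. By \eqref{hsmall} and \eqref{wb}, for $z\le h$ we have $B'=B+g\tilde w+O(\varepsilon^2)$, $|\tilde w|\le C\varepsilon$ and $|B\cdot\tilde w|\le C\varepsilon^2$. Hence, in this region,
\begin{equation}\label{G1}
\mathsf T_{k+1}(B')=T+G_1+O(\varepsilon^2),\qquad G_1:=(1-\rho_{k+1})\,g\,(B\otimes\tilde w+\tilde w\otimes B)+g f\,e_3\otimes e_3 .
\end{equation}
At $z=0$ we have $v'=\beta v_0+w$. The definitions of $\beta$, $E$ and $f$ then give the exact identity
\begin{equation}\label{traction}
\big(\mathsf T_{k+1}(B')-T\big)e_3=(1-\rho_{k+1})w+fe_3=G_1e_3\qquad\text{at }z=0 .
\end{equation}

\smallskip\noindent\textbf{Correcting the divergence.} Let a dot denote $d/dz$. Since $\tilde w$ is transported by the flow, $B\cdot\nabla\tilde w=\tilde w\cdot\nabla v$. Therefore
\[
\div G_1=F+\dot gf\,e_3,\qquad F=(1-\rho_{k+1})\big(\dot g\,\tilde w+2g\,\tilde w\cdot\nabla v\big).
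\]
The stream function of $\tilde w$ is that of $w$ composed with $\varphi_z^{-1}$. So the horizontal field $F(\cdot,z)$ has mean zero. It is bounded independently of $\lambda$, and it tends weakly to zero, uniformly in $z$. With $\zeta=\nabla\Delta^{-1}f$, set
\[
G_2=-\dot g\,(\zeta\otimes e_3+e_3\otimes\zeta)-\cR\big(F-\ddot g\,\zeta\big).
\]
Then $\div(G_1+G_2)=0$. Moreover, $G_2$ vanishes for $z\ge h$, and $G_2e_3=0$ at $z=0$. By the last paragraph of Section \ref{s:pre}, $G_2\to0$ uniformly as $\lambda\to\infty$. We fix $\lambda$ so that $|G_2|\le\varepsilon^2$.

\smallskip\noindent\textbf{Correcting the boundary value.} Let $H(x)$ be the value of $\mathsf T_{k+1}(B')-T-G_1-G_2$ at $z=0$. By \eqref{G1} and \eqref{traction}, it is a horizontal symmetric matrix field with $|H|\le C\varepsilon^2$. Fix $\kappa_0\in C_c^\infty([0,1))$ with $\kappa_0(s)=s^2/2$ near $0$. For $0<h_1<h$, let $\kappa(z)=h_1^2\kappa_0(z/h_1)$ and
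\[
G_3=\begin{pmatrix}\ddot\kappa\,H&-\dot\kappa\,\div H\\ -\dot\kappa\,(\div H)^T&\kappa\,\div\div H\end{pmatrix}.
\]
This tensor is divergence-free and equals $H$ at $z=0$. If $h_1$ is small, then $|G_3|\le C\varepsilon^2$. The tensor $T'=T+G_1+G_2+G_3$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{layer}]
Start from the constant pair $(B_{k_0},T_{k_0})=(e_3,\mathsf T_{k_0}(e_3))$. Apply Lemma \ref{bstep} for $k=k_0,k_0+1,\dots$, with heights $h\ge h_{k_0}>h_{k_0+1}>\dots\to0$. We obtain pairs $(B_k,T_k)$ with flows $\varphi^k_z$. Since $\sum_{k\ge k_0}k^{-3/2}\le Ck_0^{-1/2}$, the hypothesis $|v|\le1$ persists if $k_0$ is large. The fields $B_k$ converge uniformly on $\T^2\times[0,\infty)$ to a continuous field $\tilde B$ with $\tilde B\cdot e_3=1$ and $|\tilde B-e_3|\le Ck_0^{-1/2}$.

On $\{z\ge h_k\}$ the fields, the stresses and the flows do not change after level $k$. Hence the limits $\tilde B$, $\tilde T$ and $\Xi(x,z)=\lim_k(\varphi^k_z(x),z)$ are smooth for $z>0$. There $\tilde B$ and $\tilde T$ are divergence-free, and $\Xi$ is a volume-preserving diffeomorphism with $\Xi_*e_3=\tilde B$. The bound $|v|\le1$ at every level gives $|\Xi-\id|\le z$. With $\tilde M=\tilde T-(\tr\tilde T)\I$, this proves (a) and (b).

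For $h_{k+1}\le z\le h_k$, Lemma \ref{bstep} gives $|\tilde M-\mathsf M_{k+1}(\tilde B)|\le Ck^{-3}$. For $z\ge h_{k_0}$ we have $\tilde M=\mathsf M_{k_0}(\tilde B)$. By \eqref{ref}, the pair $(\tilde B,\tilde M)$ is a strict subsolution and satisfies (c).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arnold} V.~I. Arnold, \emph{The asymptotic Hopf invariant and its applications}, Selecta Math. Soviet. \textbf{5} (1986), 327--345 (Russian original 1974).

\bibitem{Bineau} M.~Bineau, \emph{On the existence of force-free magnetic fields}, Comm. Pure Appl. Math. \textbf{25} (1972), 77--84.

\bibitem{CL} A.~Cheskidov and X.~Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. \textbf{229} (2022), 987--1054.

\bibitem{CS} A.~Choffrut and L.~Sz\'ekelyhidi Jr., \emph{Weak solutions to the stationary incompressible Euler equations}, SIAM J. Math. Anal. \textbf{46} (2014), 4060--4074.

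\bibitem{DS} S.~Daneri and L.~Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{224} (2017), 471--514.

\bibitem{DLS} C.~De Lellis and L.~Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. \textbf{193} (2013), 377--407.

\bibitem{EPP} A.~Enciso, J.~Pe\~nafiel-Tom\'as and D.~Peralta-Salas, \emph{Steady 3d Euler flows via a topology-preserving convex integration scheme}, arXiv:2501.13632.

\bibitem{EP} A.~Enciso and D.~Peralta-Salas, \emph{Obstructions to topological relaxation for generic magnetic fields}, Arch. Ration. Mech. Anal. \textbf{249} (2025).

\bibitem{GS} M.~Giardi and L.~Sz\'ekelyhidi Jr., \emph{Onsager's conjecture for ideal magnetohydrodynamics}, arXiv:2609.19506.

\bibitem{GR} V.~Giri and R.-O. Radu, \emph{The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. \textbf{238} (2024), 691--768.

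\bibitem{Gromov} M.~Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem{Isett} P.~Isett, \emph{Nonuniqueness and existence of continuous, globally dissipative Euler flows}, Arch. Ration. Mech. Anal. \textbf{244} (2022), 1223--1309.

\bibitem{Koley} U.~Koley, \emph{An Onsager type theorem for the Euler--Boussinesq equations in two spatial dimensions}, arXiv:2502.04803.

\bibitem{Moffatt} H.~K. Moffatt, \emph{Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. Part 1}, J. Fluid Mech. \textbf{159} (1985), 359--378.

\bibitem{Nash} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem{NB} C.~S. Ng and A.~Bhattacharjee, \emph{Nonequilibrium and current sheet formation in line-tied magnetic fields}, Phys. Plasmas \textbf{5} (1998), 4028--4040.

\bibitem{Parker72} E.~N. Parker, \emph{Topological dissipation and the small-scale fields in turbulent gases}, Astrophys. J. \textbf{174} (1972), 499--510.

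\bibitem{Parker94} E.~N. Parker, \emph{Spontaneous Current Sheets in Magnetic Fields}, Oxford University Press, 1994.

\bibitem{PH} D.~I. Pontin and G.~Hornig, \emph{The Parker problem: existence of smooth force-free fields and coronal heating}, Living Rev. Sol. Phys. \textbf{17} (2020), article 5.

\bibitem{vB} A.~A. van Ballegooijen, \emph{Electric currents in the solar corona and the existence of magnetostatic equilibrium}, Astrophys. J. \textbf{298} (1985), 421--430.

\bibitem{York} J.~W. York Jr., \emph{Gravitational degrees of freedom and the initial-value problem}, Phys. Rev. Lett. \textbf{26} (1971), 1656--1658.

\end{thebibliography}

\end{document}
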